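\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\MF}{\mathcal{MF}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\title{Constructing pseudo-Anosovs with prescribed trace field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the trace fields of pseudo-Anosov homeomorphisms of the closed orientable surface of genus $g\geq 2$: they are exactly the real number fields of degree at most $3g-3$. For the proof we construct families of pseudo-Anosovs in which a polynomial satisfied by the dilatation is an affine function of $3g-3$ twisting exponents, and this function has full rank. We then show that every field of admissible degree is reached by one of these families.
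\end{abstract}

\section{Introduction}

In \cite{Th}, Thurston shows that the topology of a surface limits the arithmetic of its homeomorphisms. Let $S_g$ be the closed orientable surface of genus $g\geq2$. A homeomorphism $\phi$ of $S_g$ is \textit{pseudo-Anosov} if it preserves a transverse pair of measured foliations and multiplies their measures by $\lambda$ and $\lambda^{-1}$, for a number $\lambda>1$ called the \textit{dilatation}. Thurston proves that $\lambda$ is an algebraic integer of degree at most $6g-6$.

\begin{defn}
The \textit{trace field} of $\phi$ is the number field $\bbQ(\lambda+\lambda^{-1})\subseteq\bbR$.
\end{defn}

This field is also the trace field of the Veech group of the flat surface preserved by $\phi$ (see \cite{KS}). Its degree is at most $3g-3$ (see \cite{Th} and \cite[Theorem 1.3]{St}).

Fried \cite{Fri} asked which numbers are dilatations. For a fixed surface the question is raised by Margalit \cite[Section 10]{Mar}, and Penner \cite[Problem 5]{P2} asks for a characterization of the number fields that arise on a given surface. Earlier results control either the surface or the field. Strenner \cite{St} proves that every \textit{degree} from $1$ to $3g-3$ occurs for trace fields on $S_g$, and Lanneau and Liechti \cite{LL} obtain the same degrees in the Torelli group. These arguments use irreducibility criteria and do not prescribe the field. Pankau \cite{Pan} realizes every \textit{totally real} field, on a surface whose genus is not prescribed. For related results on dilatations up to powers, see Liechti and Pankau \cite{LP} and, in degree three, Kenyon \cite{K}.

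Our main result prescribes the surface and the field together. It says that the bound on the degree is the only restriction.

\begin{mainthm}\label{fields}
Let $g\geq 2$ and let $K\subseteq\bbR$ be a number field. Then $K$ is the trace field of an orientation-preserving pseudo-Anosov of $S_g$ if and only if
\[
[K:\bbQ]\leq 3g-3.
\]
\end{mainthm}

\begin{ex}
The field $\bbQ(2^{1/(3g-3)})$ is a trace field on $S_g$, and on no closed orientable surface of smaller genus. It cannot be obtained from Thurston's construction with two multitwists, whose trace fields are totally real \cite{HL}.
\end{ex}

Our starting point is a feature of the pseudo-Anosovs that Farber \cite{Far} builds from zig-zag maps of the interval. Their dilatations are roots of a \textit{digit polynomial}. By \cite[Theorem 3]{Far}, once the rational number labelling the zig-zag is fixed, this polynomial is an affine function of the number of critical points. Such a family traces out a line in the space of polynomials. To reach a prescribed field we look for an affine family of the largest possible dimension, which is $3g-3$.

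The natural parameters are the exponents of the Dehn twists about a pants decomposition. In general products of these exponents appear in the characteristic polynomial. Our second theorem gives families in which they do not. We write $T_\gamma$ for the Dehn twist about $\gamma$ and $\MF$ for the space of measured foliations on $S_g$.

\begin{mainthm}\label{affine}
Let $g\geq2$ and $D=3g-3$. There are a pants decomposition $e_1,\dots,e_D$ of $S_g$, a mapping class $h$, and a non-empty open cone $\calC\subseteq\MF$ with the following property. Let $\beta$ be a simple closed curve that is deep in $\calC$ (cf.\ Definition \ref{defn:deep}). Then
\[
\phi_s=T_\beta^{-1}\,T_{e_1}^{s_1}\cdots T_{e_D}^{s_D}\,h
\]
is pseudo-Anosov whenever all the integers $s_j$ are sufficiently large. If $\lambda$ is its dilatation, then $u=\lambda+\lambda^{-1}$ satisfies
\begin{equation}\label{eqn:main}
u-2=W_0(\nu)+\sum_{j=1}^D s_jW_j(\nu),\qquad \nu=\frac{4}{u+2}.
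\end{equation}
Here $W_0,\dots,W_D\in\bbQ[\nu]$ do not depend on $s$, $\deg W_0<D$, and $\deg W_j=j-1$ for $j\geq1$.
\end{mainthm}

The polynomials $W_j$ are given explicitly in Definition \ref{defn:W}. As $s$ varies, the right-hand side of (\ref{eqn:main}) runs through the points of a translated lattice that lie far inside an open cone. To deduce Theorem \ref{fields} we must show that the resulting congruences and inequalities can be met in $K$. The congruence at the prime $2$ is the delicate one, and it requires the exact form of $W_0$.

\begin{rmk}
The use of twists of opposite signs follows Thurston \cite{Th} and Penner \cite{P1}, and the effect of high twisting on a fixed mapping class was studied by Fathi \cite{Fat}. Penner computed how Dehn--Thurston coordinates change with the pants decomposition (see \cite{PH}, and \cite{ABC} for a version close to ours). The two moves of Section 3 are linear pieces of such changes of coordinates. We derive these, and the standard formulas of Section 2, directly, because half-integer terms that depend on conventions matter here.
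\end{rmk}

\begin{rmk}
The field $\bbQ(\lambda)$ has degree one or two over the trace field. We do not prescribe this extension, nor $\lambda$ itself.
\end{rmk}

The paper proceeds as follows. Section 2 reviews Dehn--Thurston coordinates. In Section 3 we construct $h$, whose key property is that on $\calC$ it changes the lengths of the pants curves by a linear map that does not involve the twists. Section 4 proves Theorem \ref{affine}. Section 5 studies the lattice spanned by the $W_j$ one prime at a time, and Section 6 proves Theorem \ref{fields}.

\section{Review of Dehn--Thurston coordinates}

This section fixes our conventions and records two formulas. General references are \cite{FLP}, \cite{PH} and \cite{FM}.

\subsection{Lengths and twists}

Fix a pants decomposition $e_1,\dots,e_D$ of $S_g$. The \textit{lengths} of $\mu\in\MF$ are the numbers $x_j=i(\mu,e_j)$. We use coordinates only for foliations whose lengths are all positive.

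A pair of pants has a reflection that fixes three \textit{seams}, one joining each pair of boundary components. Thus a boundary component contains two \textit{feet} of seams, one toward each of the other two components. In each pair of pants, $\mu$ is a system of bands of parallel arcs. This system is determined by the three lengths and is invariant under the reflection. Hence the two feet on a boundary component are antipodal for the transverse measure.

\begin{defn}
A pair of pants with boundary $a,b,c$ is \textit{dominated by $a$} if $x_a>x_b+x_c$. A \textit{type} is a choice of one boundary component in each pair of pants. A foliation has this type if every pair of pants is dominated by the chosen component.
\end{defn}

If $a$ dominates, there is a band of width $x_b$ from $a$ to $b$, a band of width $x_c$ from $a$ to $c$, and a \textit{loop band} of width $(x_a-x_b-x_c)/2$ from $a$ to itself. The feet on $a$ are the midpoints of the first two bands. On $b$, the foot toward $a$ is the midpoint of the band. The foot on $b$ toward $c$ is the \textit{break point}, where the two edges of the band meet.

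For each $j$ choose a foot on each side of $e_j$, say $p$ and $p'$. Orient $e_j$ as the boundary of the side containing $p$. The \textit{twist} $t_j$ is the signed measure from $p'$ to $p$. This is symmetric in the two sides, and moving either foot forward by $r$ in its own boundary orientation adds $r$ to $t_j$. So far $t_j$ is defined modulo $x_j$. It becomes a real number once we thicken $e_j$ to an annulus and continue the seams across it, joining $p$ to $p'$. We use the following standard facts.

\begin{enumerate}
\item The map $\mu\mapsto(x,t)$ is a homogeneous homeomorphism from the foliations with positive lengths onto $\bbR_{>0}^D\times\bbR^D$. Other choices of feet and seams change $t_j$ by a fixed integer multiple of $x_j/2$.
\item With the appropriate handedness, which we adopt for all Dehn twists, $T_{e_j}$ adds $x_j$ to $t_j$ and fixes the other coordinates.
\item Call a multicurve \textit{even} if each of its bands has an even number of arcs. An even multicurve has integer twists, so every multicurve has $t\in\frac12\bbZ^D$. Every rational point has a multiple that is an even multicurve.
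\end{enumerate}

For $\mu=(x',t')$ and $\gamma=(x,t)$ we set
\[
\langle\mu,\gamma\rangle=t'\cdot x-t\cdot x'.
\]
The ratios $t_j/x_j$ are the \textit{slopes} of $\gamma$. We write $\mu\succ\gamma$ if $t'_j/x'_j\geq t_j/x_j+2$ for all $j$. We identify a symmetric matrix $S$ with the quadratic form $x\cdot Sx$. For such an $S$ and an invertible matrix $L$, put
\[
U_S(x,t)=(x,\,t+Sx),\qquad \widehat L(x,t)=(Lx,\,(L^{-1})^{\mathsf T}t).
\]

\subsection{Intersection numbers and Dehn twists}

Let $b(\mu,\gamma)$ be the sum, over all pairs of pants, of the intersection numbers of the weighted arc systems of $\mu$ and $\gamma$, where endpoints may slide along the boundary. It is bilinear in the widths of the bands, and it vanishes if $\mu$ and $\gamma$ have the same type.

Suppose a pair of pants with boundary $a,b,c$ is dominated by $a$ for $\gamma=(x,t)$ and by $b$ for $\mu=(x',t')$. Let $w$ and $w'$ be the widths of the two loop bands. The loop bands cross each other twice, and each crosses once the band of the other system that ends on $c$. The contribution to $b(\mu,\gamma)$ is therefore
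\begin{equation}\label{eqn:pants}
2ww'+w'x_c+wx'_c=-\tfrac12\big[(x_a-x_b)(x'_a-x'_b)+x_cx'_c\big].
\end{equation}

\begin{lem}\label{lem:int}
If $\mu\succ\gamma$, then $i(\mu,\gamma)=\langle\mu,\gamma\rangle+b(\mu,\gamma)$.
\end{lem}

\begin{proof}
By homogeneity and continuity we may assume that $\mu=(x',t')$ and $\gamma=(x,t)$ are even multicurves. Give each pair of pants a hyperbolic metric with geodesic boundary. Represent the arcs by nearby parallel copies of orthogeodesics, placed symmetrically under the reflection. There are then $b(\mu,\gamma)$ crossings in the pairs of pants. Two orthogeodesics that cross in the universal cover end on four distinct boundary lines.

Identify the annulus about $e_j$ with $\bbR/\bbZ\times[0,1]$, with the seams at $0$ and $\frac12$, and make the strands straight. A strand of $\gamma$ winds by an amount that differs from $t_j/x_j$ by less than $1$, and similarly for $\mu$. Hence all crossings in the annuli have the same sign when both strands are oriented across the annulus in the same direction. Relative to its endpoints, $\gamma$ is homologous in the annulus to an untwisted symmetric family plus $t_j$ times the core, and similarly for $\mu$. By symmetry the two untwisted families have algebraic intersection zero. So the annulus contains $t'_jx_j-t_jx'_j$ crossings.

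It remains to check that a lift of a component of $\mu$ and a lift of a component of $\gamma$ cross at most once. Each follows a geodesic in the tree dual to the lifted pants decomposition. If they cross in a pair of pants, these geodesics share only one vertex, and there is no other crossing. Otherwise all crossings lie in annuli along the common segment of the two geodesics, and so have the same sign. Since each lift separates the plane, there is at most one.
\end{proof}

\begin{lem}\label{lem:twist}
Let $\beta=(x,t)$ be a simple closed curve that has a type. Let $\mu=(x',t')\succ\beta$, and put $I=i(\mu,\beta)$.
\begin{enumerate}
\item For $k\geq1$, the lengths of $T_\beta^{-k}\mu$ are $x'+kIx$.
\item Let $B$ be a symmetric matrix such that $b(\mu,\gamma)=x(\gamma)\cdot Bx'$ for all $\gamma$ of the type of $\beta$. If the lengths $x'+Ix$ have the type of $\beta$, then
\[
I=\langle U_B\mu,\beta\rangle\qquad\text{and}\qquad T_\beta^{-1}\mu=U_B\mu+I\beta .
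\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma\prec\beta$ be an even multicurve of the type of $\beta$. In the minimal position of Lemma \ref{lem:int}, $\gamma$ meets parallel copies of $\beta$ only in the annuli, and always with the same sign. The multicurve $T_\beta^k\gamma$ is obtained by resolving the crossings of $\gamma$ with $k\langle\beta,\gamma\rangle$ copies of $\beta$. Since $\beta$ has the larger slopes, the resolution is the one that respects the orientation of the strands across the annuli, just as for $T_{e_j}$. It adds the widths of the bands and the algebraic intersections with the seams. Thus $T_\beta^k\gamma=\gamma+k\langle\beta,\gamma\rangle\beta$ in coordinates.

By Lemma \ref{lem:int}, $i(\mu,\cdot)$ is linear on the convex cone of foliations $\prec\mu$ of the type of $\beta$. Therefore
\begin{equation}\label{eqn:test}
i(T_\beta^{-k}\mu,\gamma)=i(\mu,T_\beta^k\gamma)=\langle\mu+kI\beta,\gamma\rangle+b(\mu,\gamma).
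\end{equation}
Replace $\gamma$ by $T_{e_j}^{-n}\gamma$, divide by $n$, and let $n\to\infty$. Since $\frac1nT_{e_j}^{-n}\gamma$ tends to $x_j(\gamma)e_j$ in $\MF$, we obtain (1).

In (2), the formula for $I$ is Lemma \ref{lem:int}. Take $k=1$ and let the slopes of $\gamma$ be sufficiently negative. The left side of (\ref{eqn:test}) is then $\langle T_\beta^{-1}\mu,\gamma\rangle$, again by Lemma \ref{lem:int}, and the right side is $\langle U_B\mu+I\beta,\gamma\rangle$. Such $\gamma$ span $\bbR^{2D}$, which proves (2).
\end{proof}

\section{First constructions}

Our aim in this section is to build the mapping class $h$ and the cone $\calC$. We first describe two ways of replacing a pants curve by a curve whose length does not depend on any twist. We then apply them in turn to all but one of the curves of a particular pants decomposition.

\subsection{Two moves}

Let $e$ be a pants curve lying between distinct pairs of pants $(a,b,e)$ and $(c,d,e)$, and let $Y$ be the four-holed sphere they form. Two of $a,b,c,d$ may be the two sides of one pants curve. In that case their lengths agree, and the changes of twist computed below for the two sides are added.

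\begin{defn}
A \textit{tether} of width $w>x_b$ from $a$ to $b$ consists of two bands. The first has width $x_b$ and joins $a$ to $b$. The second has width $(w-x_b)/2$, and runs from $a$ along one side of the first, around $b$, and back along the other side. The tether meets $a$ in an interval of measure $w$.
\end{defn}

\begin{lem}[First move]\label{lem:move1}
Measure $t_e$ using the feet toward $b$ and toward $c$. Consider the foliations for which $a$ dominates $(a,b,e)$, $e$ dominates $(c,d,e)$, and
\[
\tfrac12x_c<t_e<\tfrac12(x_e-x_d).
\]
There is a mapping class that acts on all of them as $\widehat LU_S$, where $L$ replaces $x_e$ by $2x_a-x_e$ and
\[
S=-\tfrac12\big[(x_a-x_e)^2+x_b^2\big].
\]
In the image, $e$ dominates both adjacent pairs of pants.
\end{lem}

\begin{proof}
Put $w_b=x_a-x_e$, $w_c=2t_e$ and $w_d=x_e-2t_e$. The hypotheses give $w_b>x_b$, $w_c>x_c$ and $w_d>x_d$. Draw $Y$ as a disc with outer boundary $a$. Attach tethers of widths $w_b,w_c,w_d$ from $a$ to $b,c,d$, in counterclockwise order. The curve that surrounds $c$ and $d$ and misses the tether of $b$ has length $w_c+w_d=x_e$. Its foot toward $b$ is at the start of the tether of $c$, and its foot toward $c$ is at the middle of that tether. So its twist is $w_c/2=t_e$. This picture is therefore the given foliation on $Y$, and that curve is $e$.

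Join $d$ to $c$ by an arc that runs counterclockwise and crosses the tether of $b$ once. Let $e'$ surround $d$, $c$ and this arc. Traversed counterclockwise, $e'$ crosses the tethers of $d$, $b$ and $c$, and then crosses the tether of $b$ a second time, closer to $b$. It cuts all the bands into essential arcs, so its length is $w_c+w_d+2w_b=2x_a-x_e$. It dominates both $(a,b,e')$ and $(c,d,e')$.

We now locate the new feet.
\begin{itemize}
\item On $e'$, the foot toward $c$ is the middle of the tether of $c$. The foot toward $b$ is the middle of the second crossing of the tether of $b$.
\item On $a$, the foot toward $b$ was the middle of the tether of $b$. It is now the break point, which lies between the tethers of $c$ and $d$. It has moved forward by $w_b/2+w_c$.
\item On $b$, the foot toward $e$ was the break point, and the foot toward $e'$ is the midpoint of the band. The feet on $c$ and $d$ do not move.
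\end{itemize}
Hence, modulo the corresponding lengths, the new twists are
\[
t_{e'}=-t_e-\tfrac12w_b,\qquad t_a'=t_a+2t_e+\tfrac12w_b,\qquad t_b'=t_b-\tfrac12x_b,
\]
and the others are unchanged. These agree with $\widehat LU_S$. Indeed, $U_S$ adds $w_b/2$, $-w_b/2$, $-x_b/2$ to $t_e,t_a,t_b$, and $\widehat L$ sends $(t_e,t_a)$ to $(-t_e,t_a+2t_e)$.

The new pants decomposition has the same labelled dual graph as the old one. So an orientation-preserving homeomorphism carries it to the old one, respecting labels. The action of this homeomorphism differs from $\widehat LU_S$ in each twist by an integer multiple of the corresponding length. These integers are constant, by continuity and because the domain is convex. We remove them by composing with Dehn twists about the pants curves.
\end{proof}

\begin{lem}[Second move]\label{lem:move2}
Suppose that $a$ and $c$, or $b$ and $d$, are the two sides of one pants curve. Measure $t_e$ using the feet toward $b$ and toward $d$. Consider the foliations for which $a$ dominates $(a,b,e)$, $c$ dominates $(c,d,e)$, and $0<t_e<x_e$. There is a mapping class that acts on all of them as $\widehat LU_S$, where $L$ replaces $x_e$ by $x_a+x_c-x_e$ and
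\[
S=-(x_a-x_e)(x_c-x_e)+\tfrac12(x_b^2-x_d^2).
\]
In the image, $e$ dominates both adjacent pairs of pants.
\end{lem}

\begin{proof}
Put $w_b=x_a-x_e$ and $w_d=x_c-x_e$. Draw $Y$ as an annulus with outer boundary $a$, inner boundary $c$ and core $e$, with the hole $b$ outside $e$ and the hole $d$ inside. The foliation consists of a tether of width $w_b$ from $a$ to $b$, a tether of width $w_d$ from $c$ to $d$, and radial arcs of total width $x_e$. Going counterclockwise from $b$ to $d$ one crosses radial arcs of width $t_e$.

Let $e'$ go once around the annulus, crossing each radial arc and each tether once. It separates $a,d$ from $c,b$. Its length is $x_e+w_b+w_d=x_a+x_c-x_e$, and it dominates both new pairs of pants. Its feet toward $b$ and $d$ are the middles of the two tethers. On $a$, the old foot toward $b$ is the middle of the tether. The new foot toward $d$ is the break point, which lies $w_b/2+t_e$ further forward. The same holds on $c$, with $b$ and $d$ exchanged. On $b$ and $d$, the foot toward $e$ is the break point and the foot toward $e'$ is the midpoint of the band. Modulo the corresponding lengths we obtain
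\begin{gather*}
t_{e'}=-t_e-\tfrac12(w_b+w_d),\qquad t'_a=t_a+t_e+\tfrac12w_b,\qquad t'_c=t_c+t_e+\tfrac12w_d,\\
t'_b=t_b+\tfrac12x_b,\qquad t'_d=t_d-\tfrac12x_d.
\end{gather*}
These agree with $\widehat LU_S$. Indeed, $U_S$ adds $(w_b+w_d)/2$, $-w_d/2$, $-w_b/2$ to $t_e,t_a,t_c$, and $\widehat L$ sends $(t_e,t_a,t_c)$ to $(-t_e,t_a+t_e,t_c+t_e)$. By the first hypothesis the labelled dual graph is unchanged, and we conclude as in Lemma \ref{lem:move1}.
\end{proof}

The only length changed by either move is $x_e$. It follows that both lemmas hold for any choice of feet on the curves other than $e$.

\subsection{The mapping class $h$}

From now on we use the pants decomposition whose pairs of pants are
\[
Y_i=(e_{3i-2},e_{3i-1},e_{3i}),\qquad Y_i'=(e_{3i-1},e_{3i},e_{3i+1}),\qquad 1\leq i\leq g-1,
\]
where $e_{D+1}$ means $e_1$. Its dual graph is a cycle in which every second edge is doubled. In the \textit{initial type}, each pair of pants is dominated by its boundary curve of smallest index in $\{1,\dots,D\}$. In the \textit{final type}, it is dominated by the one of largest index.

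We apply a move to each of $e_2,e_3,\dots,e_D$, in this order, according to the following table. On each $e_j$ we use the feet required by its own move.
\[
\begin{array}{l|c|c|c}
 j & \text{move} & (a,b) & (c,d)\\ \hline
 3i-1,\ \ i<g-1 & \text{first} & (e_{j-1},e_{j+1}) & (e_{j+1},e_{j+2})\\
 3i,\ \ i\leq g-1 & \text{second} & (e_{j-1},e_{j-2}) & (e_{j-1},e_{j+1})\\
 3i+1,\ \ i<g-1 & \text{first} & (e_{j-1},e_{j-2}) & (e_{j+1},e_{j+2})\\
 D-1 & \text{second} & (e_{D-2},e_D) & (e_1,e_D)
\end{array}
\]
Let $h$ be the composition of these $D-1$ mapping classes. Let $\calC$ be the set of foliations of initial type for which the hypotheses of all the moves hold in turn. It is an open convex cone. For $2\leq j\leq D$ define linear forms
\[
\pi_j(X)=X_{j-1}\quad(j\neq D-1),\qquad \pi_{D-1}(X)=\tfrac12(X_{D-2}+X_1).
\]

\begin{prop}\label{prop:h}
Every length vector $x$ of initial type occurs in $\calC$. On $\calC$ we have $h=U_C\widehat L$, and the image has final type. Here $X=Lx$ is determined by
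\begin{equation}\label{eqn:L}
X_1=x_1,\qquad X_j=2\pi_j(X)-x_j\quad(j\geq2).
\end{equation}
The quadratic form $C(X)$ is the sum of the forms $S$ of the $D-1$ moves, each evaluated at the lengths just before that move.
\end{prop}

\begin{proof}
Suppose the moves before $e_j$ have been made. Then $a=e_{j-1}$ dominates $(a,b,e_j)$, by the previous move or, if $j=2$, by the initial type. If $3\mid j$, the previous move also shows that $c=e_{j-1}$ dominates $(c,d,e_j)$. If $3\nmid j$, no boundary curve of $(c,d,e_j)$ has been moved. This pair of pants is then dominated by $e_j$ when $j\neq D-1$, and by $e_1$ when $j=D-1$. So the conditions on the lengths hold.

The remaining condition puts the current value of $t_j$ in a non-empty open interval that depends only on $x$. A move adds multiples of $t_e$ only to twists of smaller index. Hence the current value of $t_j$ is its initial value plus a linear function of $x$, and these conditions can all be met.

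The remaining claims follow by composing Lemmas \ref{lem:move1} and \ref{lem:move2}, using the identity $\widehat LU_S=U_{S\circ L^{-1}}\widehat L$. Each pair of pants ends up dominated by the boundary curve that was moved last.
\end{proof}

Define quadratic forms
\begin{equation}\label{eqn:B}
B(X)=-\tfrac12\sum\big[(X_k-X_m)^2+X_l^2\big],\qquad Q=B+C,
\end{equation}
where the sum runs over the pairs of pants $(e_k,e_l,e_m)$, written with $1\leq k<l<m\leq D$. By (\ref{eqn:pants}), $b(\mu,\gamma)=x(\gamma)\cdot Bx(\mu)$ whenever $\gamma$ has initial type and $\mu$ has final type.

\begin{ex}
For $g=2$ we apply the second move to $e_2$ and then to $e_3$. We find
\[
Lx=(x_1,\ 2x_1-x_2,\ 4x_1-2x_2-x_3)
\]
and $Q=-(X_1-X_2)^2-(X_2-X_3)^2-(X_1-X_3)^2-X_2^2$.
\end{ex}

\section{An affine family of pseudo-Anosovs}

This section proves Theorem \ref{affine}. We first show that $\phi_s$ is pseudo-Anosov and then compute its dilatation.

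\begin{defn}\label{defn:deep}
A simple closed curve $\beta=(x,t)$ is \textit{deep in $\calC$} if $\calC$ contains the closed ball $\calU$ of radius $2$ about $\beta$, for the maximum norm on the coordinates.
\end{defn}

Fix such a curve. Write $T^s=T_{e_1}^{s_1}\cdots T_{e_D}^{s_D}$, and put
\[
\Sigma=\operatorname{diag}(s)+Q,\qquad N=U_\Sigma\widehat L .
\]
Implied constants below may depend on $\beta$ but not on $s$.

\subsection{The invariant foliation}

\begin{lem}\label{lem:fixed}
If $\min_js_j$ is large, there is $\xi\in\calU$ such that
\[
\phi_s\xi=\lambda\xi=N\xi+\lambda\beta,\qquad\text{where }\lambda=\langle N\xi,\beta\rangle>1 .
\]
\end{lem}

\begin{proof}
Let $\xi\in\calU$ and $\mu=T^sh\xi$. The lengths $X$ of $\mu$ have final type and lie in a compact subset of $\bbR_{>0}^D$ that does not depend on $s$. The slopes of $\mu$ are $s_j+O(1)$, so $\mu\succ\beta$. We have $U_B\mu=N\xi$, and
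\[
I=i(\mu,\beta)=\langle N\xi,\beta\rangle=\sum_js_jX_jx_j+O(1)
\]
is large. Thus $X+Ix$ has initial type, and Lemma \ref{lem:twist} gives $\phi_s\xi=N\xi+I\beta$.

The coordinates of $N\xi$ are $X_j$ and $s_jX_j+O(1)$. Since $x_j\geq1$, they are at most $2I$ in absolute value. So $\xi\mapsto\beta+N\xi/I$ is a continuous map of $\calU$ to itself, and Brouwer's theorem gives a fixed point.
\end{proof}

\begin{lem}\label{lem:pA}
If $\min_js_j$ is large, then $\phi_s$ is pseudo-Anosov with dilatation $\lambda$.
\end{lem}

\begin{proof}
For $\alpha\in\MF$, let $\|\alpha\|$ be the sum of its intersection numbers with a fixed finite filling collection of curves that includes $\beta$. The pairs $(\alpha,\xi')\in\MF\times\calU$ with $\|\alpha\|=1$ and $i(\alpha,\xi')=0$ form a compact set. On this set $\sum_ji(h\alpha,e_j)$ is positive, since otherwise $h\alpha$ would be a weighted sum of the $e_j$ and would meet $h\xi'$. So this sum is at least some $c>0$, independent of $s$.

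Suppose that an essential simple closed curve has finite orbit under $\phi_s$, and choose $\alpha$ in the orbit with $\|\alpha\|$ maximal. Since $\phi_s\xi=\lambda\xi$ with $\lambda>1$, we have $i(\alpha,\xi)=0$. The inequality for positive multitwists \cite[Proposition 3.4]{FM} states that
\[
i(T^sh\alpha,\beta)\geq\sum_js_j\,i(h\alpha,e_j)\,i(e_j,\beta)-i(h\alpha,\beta).
\]
The left side equals $i(\phi_s\alpha,\beta)$. Hence $\|\phi_s\alpha\|\geq(c\min_js_j-O(1))\|\alpha\|>\|\alpha\|$, a contradiction. By the Nielsen--Thurston classification, $\phi_s$ is pseudo-Anosov. Its two invariant foliations are the only projectively fixed points of $\MF$, so $\lambda$ is its dilatation.
\end{proof}

\subsection{The proof of Theorem \ref{affine}}

Let $\kappa$ be a variable and put $\nu=1-\kappa^2$. For a polynomial $f(\kappa)$ write $\overline f(\kappa)=f(-\kappa)$. The polynomials with $\overline f=f$ are the polynomials in $\nu$.

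\begin{defn}\label{defn:W}
Define a vector $P$ of polynomials in $\kappa$ by
\[
P_1=x_1,\qquad P_j=(1+\kappa)\,\pi_j(P)-\kappa x_j\quad(j\geq2).
\]
Set $W_j=P_j\overline{P_j}$ for $1\leq j\leq D$, and
\[
W_0=\overline P\cdot QP-2\kappa\sum_{j=2}^Dt_j\big(\pi_j(P)-\pi_j(\overline P)\big).
\]
All the $W_j$ lie in $\bbZ[\frac12][\nu]$.
\end{defn}

Put $\delta=x_1-x_2$, which is positive. Then $P_2=x_1+\delta\kappa$. By induction, $P_j$ has degree $j-1$. For $j\geq2$ its leading coefficient is $\delta$, except that it is $\delta/2$ when $g\geq3$ and $j\geq D-1$. Therefore $W_j$ has degree $j-1$ in $\nu$, and its leading coefficient is the square of that of $P_j$. Also $\deg_\nu W_0<D$.

\begin{proof}[Proof of Theorem \ref{affine}]
Only (\ref{eqn:main}) remains to be proved. With $\xi$ as in Lemma \ref{lem:fixed}, write $\lambda^{-1}N\xi=(y,z)$. Then $\lambda N^{-1}(y,z)=(y,z)+\beta$ and $\langle(y,z),\beta\rangle=1$. That is,
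\[
\lambda L^{-1}y=y+x,\qquad \lambda L^{\mathsf T}(z-\Sigma y)=z+t,\qquad z\cdot x-t\cdot y=1 .
\]
The eigenvalues of $L$ are $\pm1$, so the first equation determines $y$. Let $\overline y$ be its solution with $\lambda^{-1}$ in place of $\lambda$, so that $\lambda L(\overline y+x)=\overline y$. Pairing the second equation with $\overline y+x$ gives $\overline y\cdot(z-\Sigma y)=(\overline y+x)\cdot(z+t)$. By the third equation this becomes
\begin{equation}\label{eqn:eigen}
1+\overline y\cdot\Sigma y+t\cdot(y+\overline y+x)=0 .
\end{equation}

Now take $\kappa=(\lambda-1)/(\lambda+1)$. Replacing $\lambda$ by $\lambda^{-1}$ negates $\kappa$, and
\[
\nu=\frac4{u+2},\qquad \frac1{\lambda-1}=\frac{1-\kappa}{2\kappa},\qquad (\lambda-1)(\lambda^{-1}-1)=2-u=-\frac{4\kappa^2}{\nu}.
\]
By (\ref{eqn:L}), the equation for $y$ reads $(\lambda-1)y_1=x_1$ and $(\lambda+1)y_j=2\lambda\pi_j(y)-x_j$. Hence $y=P/(\lambda-1)$ and $\overline y=\overline P/(\lambda^{-1}-1)$. In particular
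\[
y_1+\frac{x_1}2=\frac{x_1}{2\kappa},\qquad y_j+\frac{x_j}2=\frac{\nu\,\pi_j(P)}{2\kappa}+\frac{\kappa x_j}2\quad(j\geq2).
\]
So $y_j+\overline y_j+x_j$ is zero for $j=1$, and equals $\nu(\pi_j(P)-\pi_j(\overline P))/(2\kappa)$ for $j\geq2$. Multiplying (\ref{eqn:eigen}) by $2-u$ gives (\ref{eqn:main}).
\end{proof}

\section{The polynomials $W_j$}

Let $\Lambda=\bbZ W_1\oplus\dots\oplus\bbZ W_D$. In this section we study the coset $W_0+\Lambda$ at each prime $\ell$. Write $\Lambda_\ell=\Lambda\otimes\bbZ_\ell$, and let $M_\ell$ be the module of polynomials in $\bbZ_\ell[\nu]$ of degree less than $D$. A rational polynomial lies in $W_0+\Lambda$ if and only if it lies in $W_0+\Lambda_\ell$ for every $\ell$.

Throughout this section we assume that
\begin{equation}\label{eqn:arith}
x_1\text{ is odd, and } p=x_1-x_2\text{ is an odd prime dividing neither }x_1\text{ nor }x_2-x_3.
\end{equation}

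\subsection{The prime $2$}

\begin{lem}\label{lem:form}
Let $\calI$ be the additive group generated by $X_{D-1}^2$, $X_D^2$, and the monomials $X_jX_k$ with $j,k\leq D-2$. Put $\sigma=X_1+X_{D-2}$. Then
\[
Q\equiv\tfrac12\sigma^2+\sigma X_{D-1}+\sigma X_D+2X_{D-1}X_D\pmod{\calI}.
\]
\end{lem}

\begin{proof}
Let $j\leq D-2$. By (\ref{eqn:L}), the length of $e_j$ before its move is an integral linear form in $X_1,\dots,X_{D-2}$ that is congruent to $X_j$ modulo $2$. The forms $S$ of the moves at $e_2,\dots,e_{D-2}$ involve only the curves $e_1,\dots,e_{D-2}$. So we may compute these forms modulo $\calI$ using the final lengths.

Let $i<g-1$. Modulo $\calI$, the move at $e_{3i-1}$ contributes half the sum of the squares of the three lengths of $Y_i$. So does the term of $Y_i$ in (\ref{eqn:B}), and the two add up to an element of $\calI$. In the same way, the move at $e_{3i+1}$ cancels the term of $Y_i'$. The move at $e_{3i}$ contributes $\frac12(X_{3i-2}^2-X_{3i+1}^2)$. The sum over $i<g-1$ is $\frac12(X_1^2-X_{D-2}^2)\equiv\frac12\sigma^2$.

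There remain the last two moves and the terms of $Y_{g-1}$ and $Y_{g-1}'$. By (\ref{eqn:L}) their sum is
\begin{multline*}
-(X_{D-1}-X_{D-2})(X_{D-1}-X_1)-(X_D-X_{D-1})^2+\tfrac12(X_{D-2}^2-X_1^2)\\
-\tfrac12(X_{D-2}-X_D)^2-\tfrac12(X_1-X_D)^2-X_{D-1}^2 .
\end{multline*}
This is congruent to $\sigma X_{D-1}+2X_{D-1}X_D+\sigma X_D$.
\end{proof}

\begin{prop}\label{prop:two}
We have $M_2\subseteq W_0+\Lambda_2$.
\end{prop}

\begin{proof}
Let $A=\bbZ_2[\kappa]$. Then $P_j\in A$ for $j\leq D-2$, and $2P_{D-1},2P_D\in A$. If $g\geq3$, the polynomials $W_1,\dots,W_{D-2},4W_{D-1},4W_D$ are integral, have degrees $0,\dots,D-1$, and have odd leading coefficients. If $g=2$, the same is true of $W_1,W_2,W_3$. Hence $M_2\subseteq\Lambda_2$, and it suffices to show that $W_0\in\Lambda_2$.

We have $2t_j\in\bbZ$. Moreover $\pi_j(P)-\pi_j(\overline P)$ is the odd part of $2\pi_j(P)\in A$. So the second term of $W_0$ lies in $M_2$.

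The first term, $\overline P\cdot QP$, is obtained from $Q$ by replacing each monomial $X_jX_k$ with the even part of $P_j\overline{P_k}$. This substitution sends $\calI$ into $\Lambda_2$. It remains to treat the four terms in Lemma \ref{lem:form}. Put $F=P_1+P_{D-2}\in A$ and $H=F\overline F$. Modulo $A$ we have
\[
P_{D-1}\equiv\tfrac12(1+\kappa)F,\qquad P_D\equiv\tfrac12(1+\kappa)^2F .
\]
Therefore, modulo $\bbZ_2[\nu]$, the four terms are sent to
\[
\tfrac12H,\qquad \tfrac12H,\qquad \tfrac12(1+\kappa^2)H,\qquad \tfrac12(1-\kappa^2)H .
\]
These add up to $2H$. So the image of the sum of the four terms is integral. It has degree less than $D$, and thus lies in $M_2$.
\end{proof}

\subsection{The odd primes}

\begin{prop}\label{prop:odd}
Let $\ell$ be an odd prime and let $G\in M_\ell$.
\begin{enumerate}
\item If $\ell\nmid px_1$, then $G\in W_0+\Lambda_\ell$.
\item If $\ell\mid x_1$ and $G(1)\in x_1^2\bbZ_\ell$, then $G\in W_0+\Lambda_\ell$.
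\item There is a linear map $f:M_p\to\bbZ_p$, congruent modulo $p$ to the coefficient of $\nu^{D-1}$, whose kernel is contained in $\Lambda_p$.
\end{enumerate}
\end{prop}

\begin{proof}
All of $W_0,\dots,W_D$ lie in $M_\ell$. In case (1), the leading coefficients of $W_1,\dots,W_D$ are units, so $\Lambda_\ell=M_\ell$.

In case (2), the leading coefficients of $W_2,\dots,W_D$ are units. So $G-W_0$ is a $\bbZ_\ell$-combination of $W_2,\dots,W_D$ plus a constant. At $\nu=1$ we have $\kappa=0$ and $P_j=x_1$ for all $j$. Hence $W_j(1)\in x_1^2\bbZ_\ell$ for $0\leq j\leq D$, and the constant is a multiple of $W_1=x_1^2$.

For (3), reduce modulo $p$. Then $P_2\equiv x_1$ and $P_3\equiv x_1+(x_2-x_3)\kappa$. By (\ref{eqn:arith}) and induction, the reduction of $P_j$ has degree exactly $j-2$ for $j\geq2$. So the reductions of $W_2,\dots,W_D$ are a basis of the polynomials of degree less than $D-1$. Consequently $W_2,\dots,W_D,\nu^{D-1}$ is a basis of $M_p$, and we let $f$ be the last coordinate in this basis.
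\end{proof}

\section{Pseudo-Anosovs with prescribed trace field}

We now prove Theorem \ref{fields}. Fix a number field $K\subseteq\bbR$ of degree $d\leq D$, with ring of integers $\calO_K$. Until the last paragraph of the proof we assume that $g=2$ or $d\geq3$.

For $\theta\in\calO_K$, let $\theta_2,\dots,\theta_d$ be its images under the other embeddings of $K$ in the complex numbers. Set
\begin{gather*}
R_\theta(z)=(z+1)^{D-d}(z-\theta)\prod_{i=2}^d(z-\theta_i)=z^D+r_1z^{D-1}+\dots+r_D,\\
G_\theta(\nu)=-4(1+r_1+r_2\nu+\dots+r_D\nu^{D-1}).
\end{gather*}
Both have integer coefficients. If $u=4z-2$ and $\nu=4/(u+2)=1/z$, then
\begin{equation}\label{eqn:RG}
u-2-G_\theta(\nu)=4z^{1-D}R_\theta(z).
\end{equation}
We therefore look for $\beta$ and $\theta$ such that $G_\theta=W_0+\sum s_jW_j$ with large integers $s_j$.

\subsection{Choosing the curve $\beta$}

\begin{lem}\label{lem:cone}
There are $\rho>0$ and $0<\epsilon<\frac12$ with the following property. If $0<x_j<\epsilon x_1$ for all $j\geq2$, then
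\[
V(\nu)=(1+\nu)^{D-d}(1+\rho\nu)^{d-1}
\]
has positive coordinates in the basis $W_1,\dots,W_D$.
\end{lem}

\begin{proof}
As the ratios $x_j/x_1$ with $j\geq2$ tend to $0$, each $W_j/x_1^2$ with $j\geq1$ tends to a polynomial $W_j^0$ of degree $j-1$ with positive leading coefficient. It suffices to choose $\rho$ so that $V$ has positive coordinates in this limiting basis. For $j\leq D-2$ the limit of $P_j/x_1$ is $(1+\kappa)^{j-1}$, so $W_j^0=\nu^{j-1}$. If $g=2$ this holds for all $j$, and any $\rho$ will do.

Suppose $d\geq3$, and let $\rho$ be small. The coordinate of $V$ along $W_D^0$ is a positive constant times $\rho^{d-1}$. The coefficient of $\nu^{D-2}$ in $V$ is $(d-1)\rho^{d-2}+O(\rho^{d-1})$, so the coordinate along $W_{D-1}^0$ is positive and is $O(\rho^{d-2})$. Each lower coefficient of $V$ is at least $\rho^{d-3}$. The remaining coordinates differ from these coefficients by $O(\rho^{d-2})$, so they are positive too.
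\end{proof}

\begin{lem}\label{lem:beta}
There is a simple closed curve $\beta=(x,t)$, deep in $\calC$, such that $x_j<\epsilon x_1$ for $j\geq2$, condition (\ref{eqn:arith}) holds, and $p$ splits completely in $K$.
\end{lem}

\begin{proof}
Rapidly decreasing lengths have initial type. By Proposition \ref{prop:h}, the inequalities $x_j<\epsilon x_1$ therefore define a non-empty open subcone $\calC'$ of $\calC$. Simple closed curves are projectively dense in $\MF$, so $\calC'$ contains one, say $\gamma$.

Next we find a simple closed curve $\beta_0$ with lengths $(3,2,1,3,2,1,\dots)$. When cut along $e_1$, a multicurve with these lengths consists of three arcs from one side of $e_1$ to the other. It thus defines a permutation of three points. Adding $1$ to its second twist composes this permutation with a transposition, and adding $1$ to its first twist composes it with a $3$-cycle. So we can make the permutation a $3$-cycle, and the multicurve is then connected. After twisting about the $e_j$ we may assume $\beta_0\succ\gamma$.

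Let $\beta=T_\gamma^{-n}\beta_0$. As $n\to\infty$, $\beta/n$ tends to a positive multiple of $\gamma$. So for large $n$ the curve $\beta$ lies in $\calC'$ and is deep in $\calC$. By Lemma \ref{lem:twist}(1), its lengths are
\[
x=(3,2,1,\dots)+nm,\qquad\text{where } m=i(\beta_0,\gamma)\,x(\gamma).
\]
Put $q=m_1-m_2>0$. Infinitely many primes split completely in the field generated by $K$ and the $2q$-th roots of unity. Let $p$ be a large such prime. Then $p\equiv1\pmod{2q}$, and we take $n=(p-1)/q$. This gives $x_1-x_2=p$, and $x_1$ is odd because $n$ is even. Modulo $p$ we have $nq\equiv-1$, so
\[
qx_1\equiv2m_1-3m_2,\qquad q(x_2-x_3)\equiv m_1-2m_2+m_3 .
\]
Since $m_2<m_1/2$, the right-hand sides are positive integers, and they do not depend on $p$. Hence a large $p$ divides neither $x_1$ nor $x_2-x_3$.
\end{proof}

We fix this curve $\beta$, and with it the polynomials $W_j$.

\subsection{Completing the proof of Theorem \ref{fields}}

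\begin{lem}\label{lem:coset}
There are $\theta_0\in\calO_K$ and an integer $k\geq1$ such that $G_\theta\in W_0+\Lambda$ for all $\theta\in\theta_0+k\calO_K$.
\end{lem}

\begin{proof}
Using the characteristic polynomial of multiplication by $\theta$, we extend $\theta\mapsto G_\theta$ to a continuous map $\calO_K\otimes\bbZ_\ell\to M_\ell$. The condition $G_\theta\in W_0+\Lambda_\ell$ is open, since $\Lambda$ has full rank. By Propositions \ref{prop:two} and \ref{prop:odd}(1), it holds for every $\theta$ unless $\ell\mid px_1$. By the Chinese remainder theorem, it is enough to find one solution in $\calO_K\otimes\bbZ_\ell$ for each $\ell\mid px_1$.

If $\ell\mid x_1$, take $\theta=1$. Then $G_\theta(1)=-4R_\theta(1)=0$, and Proposition \ref{prop:odd}(2) applies.

If $\ell=p$, then $\calO_K\otimes\bbZ_p=\bbZ_p^d$. Take $\theta=(v,1,\dots,1)$, so that
\[
R_\theta(z)=(z-v)(z-1)^{d-1}(z+1)^{D-d}.
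\]
Then $G_\theta$ is an affine function of $v$, and its coefficient of $\nu^{D-1}$ is $\pm4v$. With $f$ as in Proposition \ref{prop:odd}(3), $f(G_\theta)$ is therefore an affine function of $v$ whose slope is a unit. Choose $v\in\bbZ_p$ with $f(G_\theta)=f(W_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
The necessity of $d\leq3g-3$ is the known bound recalled in the introduction. We prove sufficiency.

By Lemma \ref{lem:cone} there is $0<\eta<\rho$ such that, whenever $|\theta_i+\rho|<\eta$ for all $i\geq2$, the polynomial
\[
V_\theta(\nu)=(1+\nu)^{D-d}\prod_{i=2}^d(1-\theta_i\nu)
\]
has coordinates in the basis $W_1,\dots,W_D$ that are bounded below by a fixed positive constant.

The coset $\theta_0+k\calO_K$ contains arbitrarily large positive $\theta$ satisfying these inequalities. This is clear if $d=1$. For $d>1$ we use the strong approximation theorem \cite[Chapter II, \S15]{CF}, by which $k\calO_K$ is dense in the product of the Archimedean completions of $K$ other than the given real one. It provides one element of the coset satisfying the inequalities. It also provides non-zero $a\in k\calO_K$ whose other conjugates are arbitrarily small. Such an $a$ has arbitrarily large absolute value, since its norm is a non-zero integer, and we add $|a|$ to the first element.

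For these $\theta$, Lemma \ref{lem:coset} gives integers $s_j$ with $G_\theta=W_0+\sum s_jW_j$. On the other hand, $G_\theta=4\theta V_\theta+O(1)$ coefficient by coefficient. So every $s_j$ tends to $+\infty$ with $\theta$. For large $\theta$, Theorem \ref{affine} shows that $\phi_s$ is pseudo-Anosov. By (\ref{eqn:main}) and (\ref{eqn:RG}), the positive number $(\lambda+\lambda^{-1}+2)/4$ is a root of $R_\theta$. All roots other than $\theta$ have negative real part. Therefore
\[
\lambda+\lambda^{-1}=4\theta-2 .
\]
Since $\theta\neq\theta_i$ for $i\geq2$, the number $\theta$ generates $K$. So $K$ is the trace field of $\phi_s$.

Finally, suppose $g\geq3$ and $d\leq2$. The case already proved gives a pseudo-Anosov of $S_2$ with trace field $K$. Some power of it lifts to an unbranched cover $S_g\to S_2$ of degree $g-1$. The lift has dilatation $\lambda^n$ for some $n\geq1$, and $\lambda^n+\lambda^{-n}\in K$. If $d=2$ and $\theta$ is large, then $4\theta-2>|4\theta_2-2|>2$. Hence $\lambda^n+\lambda^{-n}$ exceeds its conjugate in absolute value, and so it generates $K$.
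\end{proof}

\end{document}
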